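\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\lam}{\lambda}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Saturation in types $E_6$ and $E_7$]{Every integer greater than one is a saturation factor for $E_6$ and $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any number of dominant weights of $E_6$ or $E_7$ which satisfy the eigenvalue inequalities and whose sum lies in the root lattice. We show that after dilation by any integer $N\ge2$ the corresponding tensor product contains an invariant vector. A counterexample to the saturation conjecture for these groups would therefore have to be a primitive lattice vector. The proof slides a polygon in a Euclidean building along the axis of its holonomy.
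\end{abstract}

\maketitle

\section{Introduction}

Klyachko \cite{Kl} showed that the inequalities on the eigenvalues of a sum of Hermitian matrices also govern tensor products of representations of $SU(n)$. Agnihotri and Woodward \cite{AW} found the multiplicative counterpart, in which products of unitary matrices govern fusion products. In both statements the highest weights must first be multiplied by an unspecified integer $N$. To recover the representation theory from the inequalities one has to know which $N$ will do.

For $SU(n)$ one may take $N=1$. This is due to Knutson and Tao \cite{KT} for tensor products and to Belkale \cite{Be} for fusion products. Kapovich and Millson \cite{KM06} conjectured that $N=1$ works for tensor products in all simply laced types. For triple products this was verified for $\mathrm{Spin}(8)$, $\mathrm{Spin}(10)$ and $\mathrm{Spin}(12)$ in \cite{KKM,Ki}, and was recently proved for all even spin groups \cite{OAI}. For $E_6$ and $E_7$ the general theorem of \cite{KM08} gives $N=36$ and $N=144$.

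Our main result, Theorem \ref{main}, says that for $E_6$ and $E_7$ every $N\ge2$ works, for any number of factors. We fall short of the conjecture itself: the value $N=1$ is not settled here, and neither is the group $E_8$.

The argument runs as follows. A solution of the eigenvalue problem gives a polygon in a building, which can be chosen to have as few folds as possible. The roots of the folds generate a sublattice of the root lattice, and the index of this sublattice is the obstruction to integrality (Section 3). We add one more fold. The holonomy of the polygon then acquires an axis, and we slide the polygon along it. It can be stopped only at fractions with small denominator, and so it must pass a multiple of $1/N$ (Section 6). Sections 4 and 5 show that there is room for the extra fold, however singular the weights are. Section 7 converts the resulting polygon into an invariant vector.

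Folded polygons were introduced by Kapovich, Leeb and Millson \cite{KLM1,KLM2,KM08}. The idea of starting from a basis of folds, and of finding one more by a count of multiplicities, is used in type $D$ in \cite{OAI}. Our way of moving a vertex across a wall is a form of Deligne--Lusztig reduction, as in He and Nie \cite{HN}.

\section{The eigenvalue cone and saturation}

Let $\g$ be a complex semisimple Lie algebra with simply laced root system $\Phi$ of rank $r$. Let $\t$ be the real span of $\Phi$, with $(\alpha,\alpha)=2$ for $\alpha\in\Phi$. Write $W$, $Q$, $P$ for the Weyl group, the root lattice and the weight lattice, and $V_\lam$ for the irreducible representation with highest weight $\lam$. We regard elements of $\t$ as Hermitian elements of $\g$.

Let $\Delta(l)$ be the set of $\lam=(\lam_1,\dots,\lam_l)\in\t^l$ for which
\[ A_1+\dots+A_l=0 \]
has a Hermitian solution with $A_i$ conjugate to $\lam_i$. Its dominant part is a convex polyhedral cone, whose inequalities are given by Schubert calculus \cite{BS,BK}. A tuple of dominant weights lies in $\Delta(l)$ if and only if $V_{N\lam_1}\otimes\dots\otimes V_{N\lam_l}$ has a non-zero invariant for some $N\ge1$.

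\begin{theorem}\label{main}
Let $\g$ be of type $E_6$ or $E_7$, and let $\lam_1,\dots,\lam_l$ be dominant weights whose sum lies in $Q$. For every integer $N\ge2$,
\[ (V_{N\lam_1}\otimes\dots\otimes V_{N\lam_l})^{\g}\ne0
\iff (\lam_1,\dots,\lam_l)\in\Delta(l). \]
\end{theorem}

The tuples with a non-zero invariant form a semigroup, so it is enough to treat $N=2$ and $N=3$.

\begin{example}
The statement is false for groups that are not simply laced. If $\omega$ is the highest weight of the vector representation of $SO(5)$, then $3\omega$ lies in the root lattice, but $V_{N\omega}^{\otimes3}$ has an invariant only for even $N$.
\end{example}

\section{Folded polygons (after Kapovich, Leeb and Millson)}

A \emph{folded polygon} with side lengths $\lam\in\t^l$ is a piecewise linear path $\pi:[0,l]\to\t$ with $\pi(0)=\pi(l)=0$, whose velocity on $(i-1,i)$ lies in $W\lam_i$. At the integer times it has corners, where the velocity changes freely. All other changes of velocity are \emph{folds}. A fold at time $t$ replaces the velocity $d$ by $s_\beta d$, where $\beta$ is a root with
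\[ (\beta,\pi(t))>0>(\beta,d). \]
The number $(\beta,\pi(t))$ is its \emph{height}. Several folds may occur at one time, in a given order, and they may follow a corner immediately. The polygon is \emph{integral} if all heights are integers.

In a limit of folded polygons a fold may have $(\beta,\pi(t))=0$ or $(\beta,d)=0$. We delete such a fold, in the first case after applying $s_\beta$ to the rest of the path. Thus limits are again folded polygons. A fold at an integer time may be absorbed into the corner.

Let the folds have roots $\beta_1,\dots,\beta_k$ and heights $n_1,\dots,n_k$, and let $r_j$ be the reflection in the hyperplane $(\beta_j,\cdot)=n_j$. Undoing the folds gives a broken line with sides $v_i\in W\lam_i$, which runs from $0$ to $w(0)$, where $w=r_1\cdots r_k$. We call $w$ the \emph{holonomy} and write $g$ for its linear part. With $\beta_j'=s_{\beta_1}\cdots s_{\beta_{j-1}}\beta_j$ we have
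\begin{equation}\label{sum}
\sum_i v_i=\sum_j n_j\beta_j',\qquad (1-g)y=\sum_j(\beta_j,y)\beta_j'.
\end{equation}
We extend the sides to all $i\in\Z$ by $v_{i+l}=gv_i$.

Let $G$ be the adjoint group of $\g$, and $\B$ the building of $G$ over the field of formal Laurent series. Its apartments are copies of $\t$ with walls $(\alpha,\cdot)\in\Z$, and its distance function $d$ takes values in the dominant chamber. We use the following results.

\begin{theorem}[\cite{KLM1,KLM2,KM08}]\label{klm}\
\begin{enumerate}
\item[(a)] A folded polygon with side lengths $\lam$ exists if and only if $\lam\in\Delta(l)$.
\item[(b)] An integral folded polygon with side lengths in $P$ lifts to a polygon in $\B$ with special vertices and the same side lengths.
\item[(c)] Let $\lam$ be rational, and let $(B_1,\dots,B_l)$ be a tuple of Borel subgroups which is semistable for $\lam$. Then there is a polygon in $\B$ whose $i$-th side has length $\lam_i$ and points towards the chamber $B_i$ at infinity.
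\end{enumerate}
\end{theorem}

Conversely, a polygon in $\B$ based at an interior point of an alcove becomes a folded polygon under the retraction centred at that alcove. The corners of its unfolding are those of the original polygon; any change in a corner is recorded as a sequence of folds.

Sections 3--6 prove the following statement.

\begin{theorem}\label{hecke}
Suppose that $\Phi$ has no factor $E_8$ and $N\in\{2,3\}$, or that $\Phi$ has only factors of types $A$, $D$ and $N=1$. If $\lam\in P^l\cap\Delta(l)$ and $\sum\lam_i\in Q$, then there is an integral folded polygon with side lengths $N\lam$.
\end{theorem}

Until the end of Section 6 we fix a counterexample $(\Phi,N,\lam)$ with $|\Phi|$ minimal. Then $\Phi$ is irreducible, and we may assume that no $\lam_i$ is zero. For a closed subsystem $\Psi\subset\Phi$ let $\Delta_\Psi(l)$ be the eigenvalue cone of the reductive subalgebra which contains $\t$ and has roots $\Psi$. By Theorem \ref{klm}(a), if all folds of a polygon lie in $\Psi$, then $(v_i)\in\Delta_\Psi(l)$. A folded polygon for $\Psi$ is also one for $\Phi$. Minimality therefore gives
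\begin{equation}\label{ind}
\Psi\ne\Phi,\quad v_i\in W\lam_i,\quad (v_i)\in\Delta_\Psi(l)
\quad\Longrightarrow\quad \textstyle\sum v_i\notin\Z\Psi .
\end{equation}

\begin{lemma}\label{span}
For side lengths in a neighbourhood of $\lam$, the folds of every folded polygon span $\t$, and every Hermitian solution has finite centralizer in $G$.
\end{lemma}

\begin{proof}
Either failure puts Weyl conjugates of the side lengths in $\Delta_\Psi(l)$ for a proper Levi subsystem $\Psi$. This is a closed condition. It does not hold at $\lam$, by \eqref{ind} and because $Q\cap\mathbb{R}\Psi=\Z\Psi$.
\end{proof}

In particular $l\ge3$. Call a folded polygon with side lengths $\lam$ \emph{minimal} if it has exactly $r$ folds. They generate a sublattice $Q'\subset Q$, whose index $m$ we call the \emph{index} of the polygon. By \eqref{sum},
\begin{equation}\label{det}
\det(1-g)=m^2\,|P/Q|.
\end{equation}

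\begin{lemma}\label{list}
For a minimal polygon, $\sum v_i$ generates $Q/Q'$. The index $m$ and the subsystem $\Psi=\Phi\cap Q'$ are among the following:
\[
\begin{array}{c|c|l}
N&m&\Psi\\ \hline
1,3&2&D_aD_b\subset D_{a+b}\\
3&2&A_1A_5\subset E_6,\quad A_1D_6,\ A_7\subset E_7\\
3&4&A_1A_3A_3\subset E_7\\
2&3&A_2A_2A_2\subset E_6,\quad A_2A_5\subset E_7
\end{array}
\]
\end{lemma}

\begin{proof}
If $\sum v_i$ does not generate, some character of $Q$ of prime order kills both $Q'$ and $\sum v_i$. By the Borel--de Siebenthal classification its kernel is generated by roots. This contradicts \eqref{ind}. So $Q/Q'$ is cyclic, and $\Psi$ is obtained from the extended Dynkin diagram by deleting a node of mark $m$.

By \eqref{sum} the heights lie in $\frac1m\Z$, so $m$ does not divide $N$. It remains to exclude $N=2$, $m=4$. In this case $\Psi$ lies in a subsystem $A_1D_6$, whose root lattice contains $2\sum v_i$. Theorem \ref{hecke} for this subsystem, with $N=1$, gives an integral polygon with side lengths $2\lam$.
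\end{proof}

\section{Moduli of flags and straight corners}

We look for a minimal polygon with as many straight corners as possible. Let $R=-R$ be a set of roots which is stable under the reflections in the folds of $\pi$. If the side lengths are regular, put
\[ \sigma(R)=\sum_{i=1}^l\sigma_i,\qquad
\sigma_i=\#\{\alpha\in R:\ (\alpha,v_i)<0,\ (\alpha,v_{i+1})<0\}. \]

\begin{lemma}\label{count}
If $k_R$ of the folds have their root in $R$, then $\sigma(R)\le(l-2)|R|/2-k_R$.
\end{lemma}

\begin{proof}
After a small perturbation, the folds and the corners other than $0$ are at regular points. Let $I(t)$ be the number of $\alpha\in R$ which are negative on both $\pi(t)$ and $\pi'(t)$. It starts at $|R|/2$ and ends at $0$.

At a fold with root $\beta$, compare $\alpha$ with $s_\beta\alpha$, where $(\alpha,\beta)>0$. The first is larger on $\pi(t)$, and the fold gives it the larger of the two slopes. Hence $I$ does not decrease. If $\beta\in R$, the root $-\beta$ increases $I$ by one.

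Each root counted by $\sigma_l$ is negative on $\pi(t)$ at the beginning and positive at the end. So $\pi$ crosses its hyperplane, and this increases $I$ by one. Finally, at the $i$-th corner, $i<l$, the number $I$ drops by at most $|R|/2-\sigma_i$. Adding these contributions gives the inequality.
\end{proof}

For arbitrary side lengths let $c(R)=\sum_{i=1}^l\#\{\alpha\in R:(\alpha,v_i)\ne0\}$.

\begin{proposition}\label{pattern}
There is a minimal polygon with the following property. Let $R=-R$ be a $W_\Psi$-stable subset of $\Phi\setminus\Psi$ with $c(R)>2|R|$. Then for some $\beta\in R$ the sequence $(\beta,v_i)$, $i\in\Z$, has two negative terms with only zeros, possibly none, between them.
\end{proposition}

\begin{proof}
Let $n=|\Phi|/2$, and choose a regular rational $\lam'\in\Delta(l)$ near $\lam$. By Lemma \ref{span} every tuple of flags which is semistable for $\lam'$ is stable. Choose a stable tuple $(B_i)$ which maximizes $\sum\ell_i$, where $\ell_i=\dim(\n_i\cap\n_{i+1})$, the $\n_i\subset\fb_i$ are the nilradicals, and indices are taken modulo $l$. We claim that
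\begin{equation}\label{deep}
\textstyle\sum\ell_i=(l-2)n-r.
\end{equation}

Let $Z$ be the scheme of stable tuples in which each consecutive pair has the same relative position as in $(B_i)$. By maximality $Z$ is closed in the stable locus, so $Z/G$ is projective. Clearly $\dim Z\ge ln-\sum\ell_i$. A tangent vector to $Z$ is given by elements $Y_i\in\g$, taken modulo $\fb_i\cap\fb_{i+1}$, such that $b_i=Y_i-Y_{i-1}$ lies in $\fb_i$. Stability gives $\bigcap\fb_i=0$, and hence $\sum\fb_i=\g$. It follows that $Z$ is smooth of dimension $ln-\sum\ell_i$.

Restriction to $B_i\cap B_{i+1}$ identifies the characters of $B_i$ with those of $B_{i+1}$, and the corresponding equivariant line bundles on $Z$ are isomorphic. Going once round the cycle gives an automorphism of the character group. Suppose that it fixes a character $\chi_1\ne0$, with images $\chi_i$. The composite isomorphism of line bundles is then a function on $Z/G$, so it is locally constant. Its logarithmic derivative is $\pm\sum\chi_i(b_i)$, which therefore vanishes whenever $\sum b_i=0$. So the $\chi_i$ are restrictions of one linear form on $\g$. Under the Killing form this is a non-zero element of $\bigcap\fb_i$, which is impossible. Thus no non-zero character is fixed. All these line bundles are then torsion on $Z$, including the one that is ample on $Z/G$. So $Z/G$ is finite, which proves \eqref{deep}.

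Take the polygon given by Theorem \ref{klm}(c). At its $i$-th corner, the chamber germ of the incoming side is opposite to that of $B_i$, and the germ of the outgoing side is that of $B_{i+1}$. The gallery distance between the two sides is therefore at least $n-(n-\ell_i)=\ell_i$. Insert an extra vertex at a general point close to the start of the first side, and retract from it. We obtain a folded $(l+1)$-gon with
\[ \sigma(\Phi)\ge n+\textstyle\sum\ell_i=(l-1)n-r. \]
By Lemma \ref{count} it has at most $r$ folds.

Let the extra vertex tend to the start and $\lam'$ tend to $\lam$, along a sequence with constant roots and signs. By Lemma \ref{span} the limit is a minimal polygon, and no fold is lost. Lemma \ref{count}, applied to $R$ and to its complement, now shows that $\sigma(R)=(l-1)|R|/2$ for the approximating polygons.

For these polygons consider the sequences $(\alpha,v_i)$, $\alpha\in R$, modulo the shift by one period. They have $(l+1)|R|/2$ negative terms and $\sigma(R)$ adjacent pairs of negative terms. No sequence is negative throughout, because $g$ has no fixed vector. So the negative terms form exactly $|R|$ maximal runs. In the limit there are $c(R)/2>|R|$ negative terms, all within these runs. Two of them lie in the same run.
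\end{proof}

\section{A strict form of Scott's inequality}

If Hermitian operators $A_i$ on a space $V$ have sum zero and common kernel $V_0$, then
\begin{equation}\label{scott}
\textstyle\sum\operatorname{rank}A_i\ge2(\dim V-\dim V_0).
\end{equation}
This is the additive form of Scott's inequality \cite{Sc}; it follows from the complex $V\to\bigoplus\operatorname{im}A_i\to V$.

We also use a theorem of Crawley-Boevey \cite{CB}. The eigenvalue multiplicities $m_{ij}$ of a tuple of $n\times n$ matrices form a dimension vector $\mathbf m$ for a star-shaped quiver. Put $p(\mathbf m)=1+\frac12\big((l-2)n^2-\sum m_{ij}^2\big)$. If there is an irreducible tuple with sum zero, then $\mathbf m$ is a root, and $p(\mathbf m)>\sum p(\mathbf m_j)$ for every non-trivial decomposition of $\mathbf m$ into positive roots of total trace zero.

\begin{proposition}\label{strict}
Let $\Psi$ be one of the subsystems with $m=2$ or $3$ in Lemma \ref{list}. If $v_i\in W\lam_i$ and $(v_i)\in\Delta_\Psi(l)$, then $c(\Phi\setminus\Psi)>2|\Phi\setminus\Psi|$.
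\end{proposition}

\begin{proof}
Let $s\in G$ be an element of order $m$ whose centralizer $\h$ has roots $\Psi$, and let $\g_1$ be another eigenspace of $s$. Take a Hermitian solution in $\h$. By Lemma \ref{span} it kills no non-zero vector of $\g$. In particular at least three $v_i$ have a non-zero component in each simple factor of $\h$. Suppose that the proposition fails. Then \eqref{scott} is an equality for $\g_1$.

\smallskip
\emph{The case $D_aD_b$.} Here $\g_1=\C^{2a}\otimes\C^{2b}$. Since the centralizer is finite, $\C^{2a}\oplus\C^{2b}$ is a sum of pairwise non-isomorphic irreducible orthogonal subspaces. Choose non-trivial summands $U\subset\C^{2a}$ and $U'\subset\C^{2b}$. Let $f_i(x)$ and $f_i'(x)$ be the proportions of the eigenvalue $x$ of $A_i$ on $U$ and $U'$. Equality holds in \eqref{scott} for $U\otimes U'$, so $\sum_i\langle f_i,f_i'\rangle=l-2$.

Inequality \eqref{scott} for $U$ gives $\sum f_i(0)\le l-2$. For $\Lambda^2U$ it then gives $\sum|f_i|^2\le l-2$, with equality only if $\sum f_i(0)=l-2$. The same holds for $U'$. Hence $f_i=f_i'$, and all these inequalities are equalities. The two dimension vectors are proportional and have $p=1$, so by Crawley-Boevey's theorem they are equal.

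Replace $U'$ by a copy of $U$. This preserves the eigenvalues. It also preserves the conjugacy classes, except possibly for those $i$ with $f_i(0)=0$. There is at most one such $i$, since $\sum(1-f_i(0))=2$ has at least three non-zero terms, and we correct it by conjugating the copy by a reflection. The new solution has $SO(2)$ in its centralizer, contrary to Lemma \ref{span}.

\smallskip
In the remaining cases let $\fl_i$ be the centralizer of $v_i$, let $z_i=\dim(\fl_i\cap\g_1)$, and let $t_i$ be the trace of $s$ on $\fl_i$. Subtracting \eqref{scott} for $\h$ from the equality for $\g_1$ gives
\begin{equation}\label{trace}
\textstyle\sum z_i=(l-2)\dim\g_1,\qquad \sum t_i\le(l-2)\tr(s|\g).
\end{equation}
The number $t_i$ is the dimension of the centre of $\fl_i$ plus the traces on its simple factors.

\emph{The cases $m=3$.} The trace on a factor of type $A$ or $D$ is non-negative, except that it may be $-1$ on $A_2$ or $A_5$. On $E_6$ it is negative only for the centralizer $A_2A_2A_2$, when it is $-3$.

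For $A_2A_5$ we have $\tr(s|\g)=-2$. The list of Levi subsystems of $E_7$ gives $t_i\ge-2$, and $t_i\ge0$ if $v_i$ has a non-zero $A_2$-component. So $\sum t_i\ge-2(l-3)$, contrary to \eqref{trace}.

For $A_2A_2A_2$ we have $\tr(s|\g)=-3$ and $t_i\ge-1$. So $l=3$ and every $t_i=-1$. Then each $\fl_i$ has type $A_2A_2A_1$ and contains no root of $\Psi$. Thus \eqref{scott} for $\h$ reads $54>48$, and \eqref{trace} should have been strict.

\smallskip
For $m=2$ we have $\dim\fl_i=2z_i+t_i$. The traces of the non-trivial inner involutions of the simple factors are
\[
\begin{array}{c|c|c|c|c}
A_{a+b-1}&D_4&D_5&D_6&E_6\\ \hline
(a-b)^2-1&-4^*,\,4&-3^*,\,5,\,13&-6^*,\,2^*,\,6,\,26&-2^*,\,14
\end{array}
\]
Those without a star come from minuscule coweights. Suppose that $\Psi$ has a factor $A_1=\{\pm\theta\}$ and that $(\theta,v_i)\ne0$. Then $\theta$ takes only the values $0,\pm1$ on the roots of $\fl_i$, so no starred value occurs.

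\emph{The case $A_1A_5$.} Here $\tr(s|\g)=-2$. The Levi subsystems of $E_6$ give $t_i\ge-2$, and $t_i\ge0$ if $(\theta,v_i)\ne0$. This contradicts \eqref{trace} as before.

\smallskip
The proper Levi subalgebras of $E_7$ of dimension at least $31$ are $E_6$ (79), $D_6$ (67), $D_5A_1$ and $A_6$ (49), $D_5$ (47), $A_5A_1$ (39), $A_5$ (37), $D_4A_1$ and $A_4A_2$ (33), and $D_4$ (31). The traces $t_i$ are odd, and $z_i\le40$. The negative traces, with the value of $z_i$ in brackets, are
\begin{equation}\label{neg}
\begin{array}{rl}
-5:&D_6\,(36);\\
-3:&D_5A_1\,(26),\ D_4A_1\,(18);\\
-1:&E_6\,(40),\ D_5\,(24),\ A_5A_1\,(20),\ D_4\,(16),\\
&A_3A_2A_1\,(14),\ A_3A_1^2\,(12),\ A_2A_1^3\,(10),\ A_1^4\,(8).
\end{array}
\end{equation}

\emph{The case $A_1D_6$.} Here $\dim\g_1=64$ and $\tr(s|\g)=5$. Let $(\theta,v_i)\ne0$ for $i=1,2,3$. For these $i$ we have $z_i\le32$, and the projection of $\theta$ to the span of the roots of $\fl_i$ has squared length less than $2$. A factor $A_{a+b-1}$ contributes $ab/(a+b)$ to this squared length. This excludes the entries of type $A$ in \eqref{neg}, so $t_i\ge1$. If $\fl_i$ has a factor of type $D$ or $E$, then $t_i\ge5$.

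The first relation in \eqref{trace} gives $l\le4$. If $l=4$, then $z_1+z_2+z_3\ge88$. The only possibilities with $z_i>24$ are $(z_i,t_i)=(32,15)$ and $(30,7)$. So $t_1+t_2+t_3\ge21$ and $\sum t_i\ge16$, which is too large.

If $l=3$, then all $t_i\le3$, so each $\fl_i$ is of type $A$, and $z_i=24$ or $z_i\le18$. Hence the $z_i$ are $24,24,16$ and the $\fl_i$ are $A_6,A_6,A_4A_2$. They meet $D_6$ in $A_3A_2$, $A_3A_2$ and $A_2A_1^2$. This forces the $D_6$-components of the $v_i$ to have $3$, $3$ and $2$ zero coordinates. By \eqref{scott} the solution kills a plane in $\C^{12}$, so its centralizer is infinite.

\emph{The case $A_7$.} Here $\g_1=\Lambda^4\C^8$ and $\tr(s|\g)=-7$, and the solution is irreducible on $\C^8$. Again $l\le4$. If $l=4$, then \eqref{trace} and \eqref{neg} force three $z_i$ to equal $36$. The fourth $\fl_i$ then has dimension between $59$ and $65$, which is impossible.

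So $l=3$, $\sum z_i=70$ and $\sum t_i\le-7$. The solutions are listed below. The eigenvalue multiplicities on $\C^8$ are read off from $\fl_i\cap\h$.
\[
\begin{array}{c|l|l}
&\fl_1,\ \fl_2,\ \fl_3&\text{multiplicities}\\ \hline
1&D_5A_1,\ D_5A_1,\ D_4A_1&(4,2,2),\ (4,2,2),\ (2^4)\\
2&D_6,\ D_4A_1,\ D_4&(4,4),\ (2^4),\ (2^4)\\
3&D_6,\ D_4A_1,\ A_4A_2&(4,4),\ (2^4),\ (3,2,2,1)\\
4&D_6,\ D_5,\ A_2A_1^3&(4,4),\ (4,2,2),\ (2,1^6)\\
5&D_6,\ D_5A_1,\ A_2A_1^2&(4,4),\ (4,2,2),\ (2,1^6)\\
6&D_6,\ D_5A_1,\ A_1^4&(4,4),\ (4,2,2),\ (1^8)\\
7&D_6,\ A_5A_1,\ A_3A_2A_1&(4,4),\ (3,3,1,1),\ (2,2,2,1,1)
\end{array}
\]
A root of $\fl_i$ outside $\Psi$ splits the eigenvalues of $v_i$ into two halves, each with sum zero.

In rows 1 and 2 the dimension vector has $p=1$ and is divisible by $2$. In rows 3--5 it has $p=0$. In these three rows, halve the first two sets of multiplicities, and split the third by a root of the factor $A_4$ in row 3 and of the factor $A_2$ in rows 4 and 5. Both halves have type $(2,2),(2,1,1),(1^4)$ up to order, and this is a root. So rows 1--5 contradict Crawley-Boevey's theorem.

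In rows 6 and 7 we count pairs of opposite eigenvalues. The element $v_1$ has $16$ such pairs.

In row 6 the factor $A_1$ of $\fl_2$ forces $v_2=(a,a,0^4,-a,-a)$, with $10$ pairs. The element $v_3$ is orthogonal to five orthogonal $\pm1$ vectors, one of them constant. Completing these to a Hadamard matrix shows that its eight distinct eigenvalues are $\pm c_1\pm c_2\pm c_3$. This gives $4$ pairs.

In row 7 write $v_2=(a^3,b^3,c,d)$. The factor $A_1$ gives $c=-3a$ and $d=-3b$, and the factor $A_5$ then gives $b=-a$. So there are $10$ pairs. Write $v_3=(a^2,b^2,c^2,d,e)$, where the factor $A_3$ gives the half $\{a,b,c,c\}$. The orthogonal factor $A_1$ must give $\{a,a,b,b\}$, so there are at least $4$ pairs.

In both rows the total is at least $30$. By \eqref{scott} the solution kills a non-zero $\omega\in\Lambda^2\C^8$, which is non-degenerate by irreducibility. It then kills $\omega\wedge\omega\in\g_1$, a contradiction.
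\end{proof}

\section{Sliding along the axis}

A \emph{periodic polygon} is a sequence $y_i\in\t$, $i\in\Z$, together with an element $w$ of the affine Weyl group such that $y_{i+l}=wy_i$. It is \emph{generic} if no $y_i$ lies on a wall.

Consider the affine Hecke algebra over $\Z[z]$, with relations $T_s^2=zT_s+1$. Its structure constants have non-negative coefficients, and the coefficient of $T_1$ is a trace. For points $y,y'$ on no wall, let $T(y,y')$ be the basis element indexed by the relative position of their alcoves. The \emph{order} of a generic periodic polygon is the order of vanishing at $z=0$ of
\[ \tau=\tr\big(T(y_0,y_1)\,T(y_1,y_2)\cdots T(y_{l-1},y_l)\big). \]
It does not depend on the starting index.

Multiplying one generator at a time shows that the coefficient of $z^k$ in $\tau$ counts closed galleries with $k$ folds, each turning away from the alcove of $y_0$; compare \cite{GL}. So a polygon of order $k$ gives a folded polygon $\pi$ with $k$ folds, such that $y_0+\pi$ is folded along walls and unfolds to $(y_i)$. Conversely, such a $\pi$ in general position shows that the order is at most $k$. We say that an arbitrary periodic polygon \emph{has order at most $k$} if it is a limit of generic ones of order at most $k$, with the same $w$.

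We need two rules.

\emph{Crossing a wall.} Let $y_i$ cross a single wall $H$. If $y_{i-1}$ and $y_{i+1}$ lie on opposite sides of $H$, then $\tau$ is unchanged. If they lie on the same side, moving $y_i$ to the far side inserts a factor $T_s^2$, so that
\begin{equation}\label{cross}
\tau_{\rm far}=\tau_{\rm near}+z\,\tau_{\rm refl}.
\end{equation}
Here the \emph{reflected polygon} has the same vertices $y_{i-l},\dots,y_i$ at the moment of crossing, and has holonomy $r_Hw$.

\emph{Cutting a corner.} Move $y_i$, periodically, to a point $a$ of the segment $[y_i,y_{i+1}]$. If the new polygon has order at most $k$, so does the old one. Indeed $T(y_i,y_{i+1})=T(y_i,a)T(a,y_{i+1})$, and the product $T(y_{i-1},y_i)T(y_i,a)$ contains the term $T(y_{i-1},a)$.

\begin{proof}[Proof of Theorem \ref{hecke}]
Take the minimal polygon $\pi$ of Proposition \ref{pattern}. Let $R$ be the set of roots which generate $Q/Q'$. Proposition \ref{strict} gives $c(R)>2|R|$; if $m=4$ we apply it to $A_1D_6\supset\Psi$. Let $\beta\in R$ be the root supplied by Proposition \ref{pattern}.

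\emph{The axis.} Put $\eta=m(1-g)^{-1}\beta$. From $|g\eta|=|\eta|$ we get $(\beta,\eta)=m$, so $s_\beta g$ fixes $\eta$. By \eqref{sum}, $m\beta=\sum(\beta_j,\eta)\beta_j'$. Since $\beta$ generates $Q/Q'$, it follows that $\eta$ is a primitive element of $P$.

Write $\sum v_i\equiv a\beta$ modulo $Q'$, and put $t_0=-a/m$. By \eqref{sum} we have $n_j+t_0(\beta_j,\eta)\in\Z$. So $t_0\eta+\pi$ is folded along walls. It unfolds to a periodic polygon $Y=(y_i,w)$ with all vertices in $t_0\eta+P$.

Every generic polygon near $Y$ with holonomy $w$ has order $r$. Indeed, the $\beta_j'$ are linearly independent, so a small displacement of the vertices separates the folds of $\pi$ and keeps their order. This gives one nearby polygon of order at most $r$. By Lemma \ref{span} no polygon with side lengths near $\lam$ has order less than $r$. So \eqref{cross} shows that the order $r$ persists across every wall.

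\emph{Adding a fold.} Shift the indices so that
\[ (\beta,v_0)<0,\qquad (\beta,v_1)=\dots=(\beta,v_p)=0,\qquad (\beta,v_{p+1})<0, \]
where $v_i=y_i-y_{i-1}$ and $p\ge0$. The points $y_0,\dots,y_p$ lie on a wall $H$ of $\beta$. Let $Y'$ be the polygon with vertices $y_{-l},\dots,y_0$ and holonomy $r_Hw$. By induction its next sides are $v_1,\dots,v_p,s_\beta v_{p+1}$. So $y'_0,\dots,y'_p$ lie on $H$, while $y'_{-1}$ and $y'_{p+1}$ lie on the positive side. The linear part of the holonomy fixes $\eta$. We may therefore form the periodic polygons $Y'_t=Y'+(t-t_0)\eta$, with side lengths $\lam$ and vertices in $t\eta+P$.

Cut the corners $p,p-1,\dots,0$ of $Y'$ in this order, each by a much smaller amount than the one before. Each cut lifts one more vertex to the positive side of $H$, and leaves the earlier vertices of the string on $H$. At the end $y_0'$ lies above $H$ and below both of its neighbours. Translate by $(t_1-t_0)\eta$ to bring it back to $H$; here $t_1<t_0$ is close to $t_0$.

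The polygon reflected at this vertex is near $Y$ and has holonomy $w$, so its generic perturbations have order $r$. By \eqref{cross} the cut and translated polygon has order at most $r+1$. Undoing the cuts, we find that $Y'_{t_1}$ has order at most $r+1$.

\emph{Sliding.} Let $t_2$ be the largest element of $\frac1N\Z$ below $t_0$. If $Y'_{t_2}$ had order at most $r+1$, we would get a folded polygon with side lengths $\lam$ and heights in $\frac1N\Z$, contrary to hypothesis.

Now translate generic perturbations of $Y'_{t_1}$ along $-\eta$, so that the walls are crossed one at a time. At some crossing the order must rise above $r+1$, and by \eqref{cross} the reflected polygon there has order at most $r$. Let the perturbation tend to zero. We obtain $t_*\in[t_2,t_1]$ and a root $\delta$ with
\[ (\delta,\eta)\ne0,\qquad t_*(\delta,\eta)\in\Z, \]
together with a minimal polygon whose linear holonomy is $s_\delta s_\beta g$. Here $t_*\neq t_2$, since otherwise its heights would lie in $\frac1N\Z$.

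Let $m_*$ be the index of this polygon. The element $s_\beta g$ is a product of $r-1$ reflections in roots orthogonal to $\eta$ \cite{Ca}. Together with $\delta$ these roots generate a sublattice whose index is divisible by $(\delta,\eta)$. By \eqref{det} this index is $m_*$. Hence $t_*\in\frac1{m_*}\Z$.

By Lemma \ref{list}, both $t_*$ and $t_0$ lie in $\frac1{N+1}\Z$. They are distinct, and the interval $[t_*,t_0]$ does not meet $\frac1N\Z$. But every interval $[\frac j{N+1},\frac{j+1}{N+1}]$ meets $\frac1N\Z$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
For $N=1$ in type $E$ the last step fails. The indices $2$ and $3$ can then both occur, and $[\frac13,\frac12]$ contains no integer. In type $E_8$ the indices $5$ and $6$ cause the same difficulty for $N=2,3$.
\end{remark}

\section{From polygons to tensor products}

By Theorems \ref{hecke} and \ref{klm}(b) there are polygons in $\B$ with special vertices and side lengths $2\lam$ and $3\lam$. We cut them into triangles. Theorem \ref{main} then follows from the next result, which is classical in type $A$ and false in types $B_2$ and $G_2$ \cite{KLM2}.

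\begin{theorem}\label{rep}
Let $\Phi$ be $E_6$ or $E_7$. If $y_0,y_1,y_2$ are special vertices of $\B$ with $d(y_0,y_1)=\lam$, $d(y_1,y_2)=\mu$ and $d(y_0,y_2)=\nu$, then $V_\nu\subset V_\lam\otimes V_\mu$.
\end{theorem}

\begin{proof}
Join $y_1$ to $y_2$, inside an apartment, by a broken line $\gamma$ whose segments are fundamental weights of one chamber. Put $\pi(t)=d(y_0,\gamma(t))$. This is a dominant path from $\lam$ to $\nu$. By \cite{KM08} its directions lift to a sequence in $W$ which decreases in the Bruhat order. Inside a segment, a change of direction from $d_-$ to $d_+$ is a decreasing chain of reflections in roots that are integral at $\pi(t)$. If all these chains can be chosen saturated, then $\pi$ belongs to Littelmann's path model for $V_\mu$, and the theorem follows from his tensor product rule \cite{Li95}, \cite[\S10]{Li96}.

Only finitely many paths $\pi$ occur. Choose the triangle so that $\int(\rho,\pi(t))\,dt$ is maximal, where $\rho$ is half the sum of the positive roots. We show that the chains can then be saturated.

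\emph{The excess at a break point.} Let $p=\gamma(t)$ be a break point inside a segment. Identify the segment with $[0,\omega]$, and let $m$ be the denominator of $p$ as a multiple of $\omega$. Let $L$ and $U^\pm$ be the Levi and unipotent subgroups defined by $\omega$. Write $\fk_y$ for the Lie algebra of the stabilizer of a point $y$. The reductive quotient $H$ of the stabilizer of $p$ contains $L$, and is one of the groups of index $m$ in Lemma \ref{list}.

Filter the loop algebra by the values of the affine roots at $p$. For $0<j<m$ let $V_j$ be the graded piece of value $-j/m$. It is a representation of $H$, and $V_j=V_j^+\oplus V_j^-$ according to the sign of $\omega$. Let $M_j\subset V_j$ be the image of $\fk_{y_0}$. In an apartment containing $p$ and $y_0$ it is spanned by the roots that are negative on $p-y_0$. Put
\[ e_j=\dim M_j-\dim(M_j\cap V_j^+)-\dim(M_j\cap V_j^-)\ge0. \]
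Compute the two intersections in apartments containing $y_0$ and the outgoing or incoming germ of $\gamma$. This shows that $\sum e_j$ is the drop, from $d=d_-$ to $d=d_+$, in the number of positive roots $\alpha$ with $(\alpha,d)<0$ that are not integral at $\pi(t)$. So if all $e_j$ vanish, a chain that is saturated for the integral roots is saturated for $\Phi$.

Suppose that some $e_j>0$. By duality $e_j=e_{m-j}$, so we may assume that $j=1$ or $(m,j)=(4,2)$.

\emph{An auxiliary point.} Choose a torus $S\subset L$ which fixes the direction from $p$ to $y_0$, as follows. If $H$ is not simple, all of its simple factors but one lie in $L$, and we take a suitable maximal torus of their product. Otherwise $H$ has type $A_7$, and $L$ stabilizes a decomposition $\C^k\oplus\C^{8-k}$ with $k\le3$. In a suitable basis adapted to this decomposition, any flag is spanned by basis vectors and by the sums of at most $k$ disjoint pairs of them, each pair having one member in each summand. We let $S$ be the torus on which paired coordinates agree.

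The subspaces $M_j$ and $V_j^\pm$ are $S$-stable. So some weight $\bar a$ of $S$ has positive excess $e_{\bar a}$. We regard $\bar a$ as the orthogonal projection of a root, and put
\[ v=\frac jm\cdot\frac{\bar a}{|\bar a|^2},\qquad q=p+v. \]

The point $q$ lies in the closed star of $p$; that is, $(b,v)\le1/m$ for all weights $b$ of $V_1$. For $j=1$ and $H$ not simple, this holds because all $\bar b$ have the same length. For $A_7$ it holds because all coordinates of $\bar a$ and $\bar b$ are $0$ or $\pm\frac12$. For $(m,j)=(4,2)$ we have $v=\frac14(1,1,-1,-1)$ in a factor $A_3$, and it is clear.

Moreover $|v|^2<\frac12$, with one exception: $m=2$ and $v=\bar a=\alpha/2$ for a root $\alpha$ of $L$. So an affine root which is non-negative at $q$ is greater than $-1$ at $p$, apart from $\alpha-1$ in the exceptional case.

\emph{The deformation.} Let $x$ be an element near $1$ which fixes $y_0$ and $q$; all that follows takes place in a finite-dimensional quotient of this group. Factor $x=u^-\ell u^+$ in the stabilizer of $q$, according to $U^-LU^+$. By the last remark, $u^-$ fixes the part of $\gamma$ before the segment and $u^+$ fixes the part after it. Outside the exceptional case $\ell$ fixes the segment.

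Whenever $\ell$ fixes the segment, we can factor it along two opposite Borel subgroups of $L$. This gives $x=x^-x^+$, where $x^-$ fixes $y_1$ and $x^+$ fixes $y_2$. The vertex $(x^-)^{-1}y_0=x^+y_0$ then has the same distances from $y_1$ and $y_2$ as $y_0$. By semicontinuity its distances from the points $\gamma(t)$ are no smaller, and by maximality they are the same. In particular
\begin{equation}\label{stay}
d\big((u^-)^{-1}y_0,\,p\big)=d(y_0,p).
\end{equation}

The solutions $y$ of $d(y,p)=d(y_0,p)$ near $y_0$ form an orbit of the stabilizer of $p$. So a tangent vector $X$ to the locus \eqref{stay} satisfies $X^-\in\fk_p+\fk_{y_0}$, where $X^-$ is its $U^-$-component. Every vector of weight $\bar a$ in $M_j$ is the leading term of some $X\in\fk_{y_0}\cap\fk_q$, as one sees in an apartment containing $y_0$, $p$ and $q$. If this $X$ is tangent to \eqref{stay}, then the $V_j^-$-component of its leading term lies in $M_j$. Hence the locus \eqref{stay} has codimension at least $e_{\bar a}$. Outside the exceptional case it contains every $x$, which is a contradiction.

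\emph{The exceptional case.} The condition that $\ell$ fix the segment is now one equation $f(x)=0$. Its differential is the component along the affine root $\alpha-1$, so it vanishes on the vectors $X$ just used. By duality $e_{\bar a}=e_{-\bar a}$, so we may change the sign of $\alpha$.

If $\alpha$ is not orthogonal to the direction from $p$ to $y_0$, choose it to be positive on that direction. Then $\fk_{y_0}\cap\fk_q$ contains a vector on which $df\ne0$. So $f=0$ is a smooth hypersurface, the vectors $X$ are tangent to it, and we reach the same contradiction.

If $\alpha$ is orthogonal to that direction, we claim that $e_{\bar a}$ is even. It is the change, from $d_-$ to $d_+$, in the number of weights $b$ with $\bar b=\bar a$, $(b,\pi(t))<0$ and $(b,d)>0$. We may pass from $d_-$ to $d_+$ by reflections $s$ which centralize $S$. For each of them the change is a sum over pairs $\{b,sb\}$. The involution $b\mapsto\alpha-b$ reverses both signs, so it preserves the contribution of a pair. It fixes no pair, because $(b,sb)=1$ whereas $(b,\alpha-b)=-1$. This proves the claim. Thus \eqref{stay} has codimension at least two, and cannot contain the locus $f=0$.

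So all $e_j$ vanish. This proves Theorem \ref{rep}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
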